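\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The Enumeration of Finite Groups with a Bounded Number of Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an integer $d\geq 2$. We prove that there are $p^\alpha$ isomorphism classes of $d$-generator groups of order $p^n$, where $\alpha=\frac{d-1}{2}n^2+O(n^2/\log\log n)$. Earlier bounds, due to Jaikin-Zapirain, leave a factor of two in the exponent. We also prove that the number of $d$-generator groups of order at most $x$, and the number of normal subgroups of index at most $x$ in the free group of rank $d$, both have the form $x^\beta$ with $\beta=(\frac{d-1}{2}+o(1))\log_2x$. The order of magnitude of $\beta$ was established by Lubotzky in 2001.
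\end{abstract}

\section{Introduction}

Fix $d\geq 2$, and write $f_d(N)$ for the number of isomorphism classes of groups of order $N$ that can be generated by $d$ elements. How large is $f_d(N)$?

The question has a second form. Let $F$ be the free group on $x_1,\ldots,x_d$, and let $a_d(N)$ count its normal subgroups of index $N$. A group of order $N$ has at most $N^d$ generating $d$-tuples, so
\begin{equation}\label{compare}
f_d(N)\leq a_d(N)\leq N^df_d(N).
\end{equation}
The factor $N^d$ will be negligible, so we are also asking for the normal subgroup growth of a free group.

With no restriction on generators, Higman~\cite{Higman} and Sims~\cite{Sims} showed that there are $p^{(2/27+o(1))n^3}$ groups of order $p^n$. Much finer estimates have recently been obtained by Su and Xia~\cite{SuXia} and by Li and Qiao~\cite{LiQiao}. The groups that dominate these counts need about $2n/3$ generators, and less is known when $d$ is fixed. Pyber~\cite{Pyber} conjectured that $f_d(N)\leq N^{c\log N}$ for some $c=c(d)$. Mann~\cite{Mann} proved this for soluble groups, and showed that $p$-groups already give growth of this type. Lubotzky~\cite{Lubotzky} proved the conjecture in general. For $p$-groups, Jaikin-Zapirain~\cite{Jaikin} showed that
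\[
\tfrac{d-1}{4}n^2+o(n^2)\leq\log_pf_d(p^n)\leq\tfrac{d-1}{2}n^2+o(n^2).
\]
See~\cite{BSP,BNV,LS} for further discussion. As far as we know, the leading constant has not been determined for any $d\geq2$, either for $p$-groups or for finite groups in general.

In this paper we determine it in both cases. We show (Theorem~\ref{p-groups}) that
\[
\log_pf_d(p^n)=\tfrac{d-1}{2}n^2+O(n^2/\log\log n),
\]
uniformly in $p$. For an arbitrary order $N=\prod_pp^{n_p}$ we show (Theorem~\ref{general}) that
\[
\log f_d(N)=\tfrac{d-1}{2}\sum_pn_p^2\log p+o\big((\log N)^2\big).
\]
It follows (Theorem~\ref{cumulative}) that $F$ has $x^{((d-1)/2+o(1))\log_2x}$ normal subgroups of index at most $x$.

Our argument has parallels with the enumeration of finite rings by Blackburn and McLean~\cite{BM}, which builds on Sims and on Kruse and Price~\cite{KP}. They choose a basis consisting of monomials in a few generators. The products of these generators with the basis form a triangular array, and this array controls most of the multiplication. They then show that the non-nilpotent part of a ring is cheap to specify, together with its action on the radical. Our proof has three steps.
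\begin{enumerate}
\item We use a triangular array to give a \emph{lower} bound (Section~\ref{sec:p}). One generator is spent on making the basis monomial. We construct a section of $F$ in which the arrays for the other $d-1$ generators may be chosen freely.
\item We show that an arbitrary finite group offers essentially no more parameters than this (Section~\ref{sec:ext}). The result (Theorem~\ref{cohomology}) is an asymptotically sharp bound on second cohomology. As in~\cite{BM}, we must work over $\Z/p^k\Z$ and not just over $\F_p$.
\item We show that the non-abelian chief factors, and the actions on the abelian ones, can be chosen in few ways (Section~\ref{sec:general}).
\end{enumerate}
Bounding the number of $d$-generator groups by way of second cohomology is Lubotzky's idea~\cite{Lubotzky}; what is new in the second step is the constant $d-1$. Sections~\ref{sec:ext} and~\ref{sec:general} depend on the classification of finite simple groups, but Section~\ref{sec:p} does not.

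Modules are right modules. All implied constants depend on $d$ only.

\section{Finite $p$-groups}
\label{sec:p}

Let $A_\ell$ be the quotient of the free algebra $\F_p\langle X_1,\ldots,X_d\rangle$ by the ideal generated by the monomials of degree $\ell$. The map $x_i\mapsto1+X_i$ identifies $A_\ell$ with $\F_pF/I^\ell$, where $I$ is the augmentation ideal. We first count the submodules of a free $A_\ell$-module (Lemma~\ref{triangular}). We then find a large free module inside $F$, lying just below a small quotient (Lemma~\ref{free section}).

\begin{Lem}\label{triangular}
Let $u_1\geq\cdots\geq u_\ell$ be positive integers with sum $u$. A free $A_\ell$-module of rank at least $u_1$ has at least $p^\beta$ submodules of codimension $u$, where
\[
\beta=\tfrac{d-1}{2}\big(u^2-u_1^2-\cdots-u_\ell^2\big).
\]
\end{Lem}
\begin{proof}
Passing to a quotient, we may assume that the free module has basis $y_1,\ldots,y_{u_1}$. Let $V$ be a vector space with basis $e_{i,a}$, where $1\leq i\leq\ell$ and $1\leq a\leq u_i$. Put $e_{i,a}X_1=e_{i+1,a}$, reading this as zero when there is no such basis element. For $2\leq h\leq d$, let $e_{i,a}X_h$ be any linear combination of the elements $e_{j,b}$ with $j>i$. This can be done in $p^\beta$ ways, since $\beta=(d-1)\sum_{i<j}u_iu_j$. Every choice makes $V$ an $A_\ell$-module.

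The homomorphism $y_a\mapsto e_{1,a}$ is onto, so its kernel $K$ has codimension $u$. The elements $y_aX_1^{i-1}$ with $a\leq u_i$ form a basis modulo $K$, and the coefficients we chose are the coordinates of the elements $y_aX_1^{i-1}X_h$ in this basis. So different choices give different kernels.
\end{proof}

Write $\gamma_j$ for the terms of the lower central series of $F$, and $g_j$ for the number of basic commutators of weight $j$. Witt's formula gives
\begin{equation}\label{witt}
g_j=d^j/j+O(d^{j/2})\quad\text{and}\quad g_j\geq d^j/(2j).
\end{equation}
Let $Z_j=F\cap(1+I^j)$ be the terms of the Zassenhaus filtration. We use the following standard facts; see Lazard~\cite{Lazard}. We have $\gamma_j\leq Z_j$, $[Z_i,Z_j]\leq Z_{i+j}$ and $Z_j^p\leq Z_{pj}$. The $\F_p$-space $Z_j/Z_{j+1}$ has dimension $\sum_{p^i\mid j}g_{j/p^i}=g_j+O(d^{j/2})$, and the image of $\gamma_j$ in it has dimension $g_j$.

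\begin{Lem}\label{free section}
There is a constant $c=c(d)>0$ with the following property. If $k$ and $\ell$ are positive integers with $\ell d^{2\ell}\leq ck$, then $F$ has normal subgroups $S_0\leq S$ of $p$-power index such that $\log_p|F/S|=O(g_k)$ and such that $S/S_0$, under conjugation, is a free $A_\ell$-module of rank at least $g_k/2$.
\end{Lem}
\begin{proof}
We may assume that $\ell\leq k/2$. Put $S=\gamma_kZ_{k+\ell}$ and $M=S/Z_{k+\ell}$. Then $M$ is elementary abelian and is annihilated by $I^\ell$, so it is an $A_\ell$-module. It is generated as a module by the $g_k$ basic commutators of weight $k$, and
\[
\dim M\geq g_k+g_{k+1}+\cdots+g_{k+\ell-1}.
\]
Hence
\[
\log_p|F/S|\leq\sum_{j<k}g_j+O(d^{(k+\ell)/2})=O(g_k).
\]

Write $M\cong(\F_p^{g_k}\otimes A_\ell)/K$. The submodule $K$ is small, since~\eqref{witt} gives
\begin{align*}
\dim K&\leq\sum_{i=0}^{\ell-1}(d^ig_k-g_{k+i})\\
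&=\sum_{i=0}^{\ell-1}\Big(\frac{i\,d^{k+i}}{k(k+i)}+O(d^{k/2+i})\Big)=O(\ell d^\ell g_k/k).
\end{align*}
Expand each element of a basis for $K$ in terms of the monomial basis of $A_\ell$, and let $Y\leq\F_p^{g_k}$ be spanned by all the coefficients that occur. Then $K\leq Y\otimes A_\ell$, and
\[
\dim Y\leq d^\ell\dim K=O(\ell d^{2\ell}g_k/k).
\]
When $c$ is small enough, this is at most $g_k/2$. The free module $(\F_p^{g_k}/Y)\otimes A_\ell$ is a quotient of $M$, and we take $S_0$ to be the kernel of the resulting map on $S$.
\end{proof}

\begin{Thm}\label{p-groups}
For $n\geq3$ and all primes $p$, there are $p^\alpha$ isomorphism classes of $d$-generator groups of order $p^n$, where
\[
\alpha=\tfrac{d-1}{2}n^2+O(n^2/\log\log n).
\]
\end{Thm}
\begin{proof}
By~\eqref{compare}, we may count normal subgroups of $F$.

The upper bound is known~\cite{Jaikin}, but we include the short argument. Let $G=F/R$ have order $p^j$. Then $R/[R,F]\cong\Z^d\oplus M(G)$, where $M(G)$ is the Schur multiplier. By~\cite{GNY},
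\[
|M(G)|\leq|M(G/G')|\,|G'|^{d-1}\leq p^{(d-1)j}.
\]
So at most $p^{(d-1)j+d}$ subgroups of index $p$ in $R$ are normal in $F$. Multiplying over $0\leq j<n$ gives $\alpha\leq\frac{d-1}{2}n^2+O(n)$.

For the lower bound we may assume that $n$ is large in terms of $d$. Put $\ell=\lfloor\frac14\log_d\log_dn\rfloor$, and let $k$ be least such that $g_k\geq4n/\ell$. Then $g_k=O(n/\ell)$ and $k\sim\log_dn$. Thus $\ell d^{2\ell}=o(k)$, and Lemma~\ref{free section} applies. Put
\[
u=n-\log_p|F/S|=n-O(n/\ell),
\]
and divide $u$ into parts $u_1\geq\cdots\geq u_\ell$ that differ by at most $1$. We have $u_1\leq2n/\ell\leq g_k/2$. Each submodule of codimension $u$ in $S/S_0$ lifts to a normal subgroup of index $p^n$ in $F$. By Lemma~\ref{triangular} there are at least $p^\beta$ of these, where
\[
\beta\geq\tfrac{d-1}{2}(u^2-u_1u)=\tfrac{d-1}{2}n^2-O(n^2/\ell).\qedhere
\]
\end{proof}

\section{Extensions of finite groups}
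\label{sec:ext}

Fix a prime $p$. For a finite group $G$, write $\lambda(G)$ for the exponent of $p$ in $|G|$. We write $\Hom_F$ for groups of $F$-equivariant homomorphisms, with $F$ acting on its normal sections by conjugation. Dimensions are over $\F_p$ unless we say otherwise.

Let $R$ be normal of finite index in $F$, and let $W$ be an irreducible $\F_p[F/R]$-module. The aim of this section is to show that $\dim\Hom_F(R,W)$ is at most about $(d-1)\lambda(F/R)\dim W$. We move down a chief series. Each factor contributes the expected amount, together with two unwanted terms of the same order of magnitude, one from commutators and one from $p$th powers. Lemmas~\ref{one type} and~\ref{chain} remove the first term, and Lemma~\ref{lift} removes the second.

We require the following consequences of the classification.
\begin{enumerate}
\item[(C1)] If $U$ is a faithful irreducible module for a finite group $H$, then $\dim H^1(H,U)\leq\frac12\dim U$ (Guralnick and Hoffman~\cite{GH}) and $\dim H^2(H,U)\leq18.5\dim U$ (Guralnick, Kantor, Kassabov and Lubotzky~\cite{GKKL}).
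\item[(C2)] There are at most two simple groups of any given finite order. A finite non-abelian simple group $T$ is $2$-generated, and so is $M(T)$.
\end{enumerate}
By a theorem of Schur, the square of the exponent of $M(T)$ divides $|T|$. So (C2) implies that $|M(T)|$ divides $|T|$. We also recall that $M(\SL_2(2^e))$ is trivial for $e\geq3$.

If $L$ is a finite $\F_pF$-module on which a normal subgroup $S$ acts trivially, then freeness of $F$ gives
\begin{equation}\label{euler}
\dim H^1(F,L)=(d-1)\dim L+\dim L^F
\end{equation}
and the exact sequence
\begin{equation}\label{five}
0\to H^1(F/S,L)\to H^1(F,L)\to\Hom_F(S,L)\to H^2(F/S,L)\to0.
\end{equation}

The next two lemmas use the following notation. Let $D$ be a finite abelian $p$-group of rank $\delta$ on which $F$ acts. Let $R\leq C$ be normal subgroups of finite index in $F$, with $C$ acting trivially on $D$. Choose a chief series of $F/R$ through $C/R$, and write its lower part as
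\[
C=R_0>R_1>\cdots>R_s=R.
\]
Put $U_j=R_j/R_{j+1}$ and
\[
\iota_j=\lambda(\Hom_F(R_{j+1},D))-\lambda(\Hom_F(R_j,D)).
\]

For a finite group $U$ on which $F$ acts, consider central extensions $D\to E\to U$ together with an action of $F$ on $E$ that induces the given actions on $D$ and $U$. Their equivalence classes form an abelian group $\cE(U)$ under the Baer sum. Each $\phi\in\Hom_F(R_{j+1},D)$ gives such an extension of $U_j$, namely
\[
E_\phi=(D\times R_j)/\{(-\phi(r),r):r\in R_{j+1}\}.
\]
The map $\phi\mapsto E_\phi$ is a homomorphism to $\cE(U_j)$, and its kernel consists of those $\phi$ that extend equivariantly to $R_j$. Writing $I_j$ for its image, we obtain
\begin{equation}\label{increment}
\iota_j=\lambda(I_j)-\lambda(\Hom_F(U_j,D)).
\end{equation}
An element of $R_j$ acts on $E_\phi$ as conjugation by its image. Hence
\begin{equation}\label{inner}
\begin{gathered}
R_{j+1}\text{ acts trivially on }E_\phi,\\
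R_j\text{ acts trivially on }E_\phi\text{ if and only if }E_\phi\text{ is abelian.}
\end{gathered}
\end{equation}

Finally, let $U$ be an irreducible $\F_p[F/R]$-module. Given an extension $D\to E\to U$ of $\Z[F/R]$-modules, multiplication by $p$ induces an element of $\Hom_F(U,D/pD)$. This element is zero exactly when the extension splits as an abelian group. The elements that arise form a subspace, and we write $\varepsilon(U)$ for its dimension. We put $\varepsilon(U_j)=0$ when $U_j$ is not a $p$-group.

\begin{Lem}\label{one type}
Let $U$ be an irreducible $\F_p[F/R]$-module for which the set $J=\{j:U_j\cong U\}$ is non-empty. Put $u=\dim U$, $e=\dim\End_F(U)$ and $H=F/C_F(U)$. Then
\[
\sum_{j\in J}\iota_j\leq|J|\big((d-1)u\delta+2\varepsilon(U)\big)+e\delta.
\]
The last term may be omitted unless one of the following holds:
\begin{enumerate}
\item[\textup{(i)}] $U$ is isomorphic to a chief factor of $F/C$;
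\item[\textup{(ii)}] $p=2$, $H\cong\SL_2(2^e)$ with $e\geq2$, and $U$ is the natural module.
\end{enumerate}
\end{Lem}
\begin{proof}
Identify each $U_j$ for $j\in J$ with $U$, and write $\varepsilon=\varepsilon(U)$. Let $j_0=\min J$, and note that $R_{j_0}$ acts trivially on $U$. Put $L=\Hom(U,D)$, which has dimension $u\delta$. For $j\geq j_0$ put
\[
h_j=\dim H^1(F/R_j,L),\qquad h=\dim H^1(F,L),
\]
so $h_j\leq h$. Let $\cB$ be the space of $F$-equivariant alternating bilinear maps $U\times U\to D$, and let $t=\dim\cB$. As $\cB$ embeds in $\Hom_F(U,L)$ and $U$ is irreducible,
\begin{equation}\label{t bound}
t\leq\dim\Hom_F(U,L)\leq e\delta.
\end{equation}

For $j\geq j_0$, let $\cE_j\leq\cE(U)$ consist of the extensions on which $R_j$ acts trivially, and let $\cA_j\leq\cE_j$ consist of those that are abelian. Taking commutators gives a homomorphism $\cE_j\to\cB$ with kernel $\cA_j$. The members of $\cA_j$ that split as abelian groups are classified by $H^1(F/R_j,L)$, so
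\[
h_j\leq\lambda(\cA_j)\leq h_j+\varepsilon.
\]
For $j\in J$, put $b_j=\lambda(I_j/(I_j\cap\cA_j))$. By~\eqref{inner}, $I_j\leq\cE_{j+1}$ and $I_j\cap\cE_j=I_j\cap\cA_{j+1}=I_j\cap\cA_j$. Therefore
\begin{equation}\label{b bound}
b_j\leq t\quad\text{and}\quad b_j\leq\lambda(\cE_{j+1}/\cE_j).
\end{equation}
Since $L^F=\Hom_F(U,D)$, equations~\eqref{euler} and~\eqref{increment} give
\[
\iota_j\leq(d-1)u\delta+\varepsilon+(h_j+b_j-h).
\]
Put $\Delta=\sum_{j\in J}(h_j+b_j-h)$. It suffices to show that $\Delta\leq\varepsilon+t$ always, and that $\Delta\leq\varepsilon$ unless (i) or (ii) holds.

Let $t_0$ be the dimension of the image of $\cE_{j_0}$ in $\cB$. By~\eqref{b bound},
\[
\sum_{j\in J}b_j\leq\lambda(\cE_s)-\lambda(\cE_{j_0})\leq(h+\varepsilon+t)-(h_{j_0}+t_0).
\]
Hence
\begin{equation}\label{Delta}
\Delta\leq\varepsilon+(t-t_0)-\sum_{j\in J,\,j>j_0}(h-h_j),
\end{equation}
and the first assertion follows. We have two ways of removing the term $t-t_0$.

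Suppose first that $p$ is odd or that $p$ does not divide $|H|$. Then each $\beta\in\cB$ can be written as $\beta(x,y)=\beta'(x,y)-\beta'(y,x)$ with $\beta'$ bilinear and equivariant. For odd $p$, take $\beta'=\frac12\beta$. Otherwise the values of $\beta$ span an $\F_pH$-module; choose any suitable bilinear map into this module and average it over $H$. The extension with cocycle $\beta'$ and coordinatewise action lies in $\cE_{j_0}$ and has commutator map $\beta$. So $t_0=t$ and $\Delta\leq\varepsilon$.

Secondly, for $j\geq j_0$ let $r_j$ be the dimension, over the field $\End_F(U)$, of the image of $H^1(F,U)$ in $\Hom_F(R_j,U)$. We claim that
\begin{equation}\label{deficit}
h-h_j\geq r_jt.
\end{equation}
Choose cocycles $c_1,\ldots,c_{r_j}\colon F\to U$ whose restrictions to $R_j$ are independent. As $U$ is irreducible, together they map $R_j$ onto $U^{r_j}$. So if $\theta_1,\ldots,\theta_{r_j}\in\Hom_F(U,L)$ are not all zero, the cocycle $\sum_i\theta_i\circ c_i$ is non-zero on $R_j$. The claim now follows from~\eqref{five} and~\eqref{t bound}.

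Suppose that $r_{j_0}\geq2$. If $|J|=1$, then~\eqref{b bound} and~\eqref{deficit} give $\Delta\leq t-2t\leq0$. Otherwise let $j_1$ be the second element of $J$. The difference $r_j-r_{j+1}$ is at most the dimension of $\Hom_F(U_j,U)$ over $\End_F(U)$, which is $1$ for $j\in J$ and $0$ for other $j$. So $r_{j_1}\geq1$, and~\eqref{Delta} and~\eqref{deficit} give $\Delta\leq\varepsilon$.

We are left with the case when $p=2$, $|H|$ is even and $r_{j_0}\leq1$. Assume that (i) fails. Then $U$ is not a chief factor of $F/R_{j_0}$, so $\Hom_F(C_F(U)/R_{j_0},U)=0$. Hence $H^1(F/R_{j_0},U)=H^1(H,U)$. By~\eqref{euler}, \eqref{five} and (C1),
\[
e\geq er_{j_0}\geq u-\dim H^1(H,U)\geq u/2.
\]
Now $e$ divides $u$, and $u\neq e$ because $|H|$ is even. So $u=2e$ and $H^1(H,U)\neq0$. The latter condition shows that $H$ has no non-trivial normal subgroup of odd order. It has no non-trivial normal $2$-subgroup either, as $U$ is faithful and irreducible. Thus $H$ is an insoluble subgroup of $\GL_2(2^e)$ containing no non-trivial scalars. By Dickson's list of the subgroups of $\mathrm{PGL}_2(2^e)$ (see~\cite[II.8.27]{Huppert}), $H\cong\SL_2(2^f)$ for some $f\geq2$. The absolutely irreducible $2$-dimensional modules for this group in characteristic $2$ are the Galois twists of the natural module. So $f=e$, and (ii) holds.
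\end{proof}

\begin{Lem}\label{chain}
In the notation above,
\[
\lambda(\Hom_F(R,D))\leq\lambda(\Hom_F(C,D))+(d-1)\delta\lambda(F/R)+2\sum_j\varepsilon(U_j)+O(\delta).
\]
\end{Lem}
\begin{proof}
We must bound $\sum_j\iota_j$. Give each factor $V$ in the chief series of $F/R$ an allowance of $(d-1)\delta\lambda(V)$. The allowances sum to $(d-1)\delta\lambda(F/R)$, and those of the $p$-groups $U_j$ cover the main terms in Lemma~\ref{one type}.

Suppose that $U_j$ is not a $p$-group. Then $\Hom(U_j,D)=0$, so a splitting of a central extension of $U_j$ by $D$ is unique, and hence is $F$-invariant. Therefore $\cE(U_j)$ embeds in $H^2(U_j,D)$. This group is trivial if $U_j$ is abelian. If $U_j\cong T^k$ with $T$ non-abelian simple, it is $\Hom(M(T)^k,D)$, and so
\[
\iota_j\leq\delta k\lambda(M(T))\leq\delta\lambda(U_j).
\]
In both cases $\iota_j$ is covered by the allowance of $U_j$.

It remains to cover the term $e\delta$ for each exceptional module $U$ in Lemma~\ref{one type}. In case (i) we use a factor isomorphic to $U$ that lies above $C$; its allowance is at least $u\delta\geq e\delta$. In case (ii), $U$ is determined by $C_F(U)$, and the chief series has a factor isomorphic to $\SL_2(2^e)$ with centraliser $C_F(U)$. Its allowance is at least $e\delta$. When $e\geq3$ none of this allowance has been used, because the multiplier is trivial. At most $60^d$ modules fall under case (ii) with $e=2$, and these contribute $O(\delta)$.
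\end{proof}

We now construct a module $D$ for which all the numbers $\varepsilon(U)$ vanish.

\begin{Lem}\label{lift}
Let $R$ be normal of finite index in $F$, and put $n=\lambda(F/R)$. Let $W$ be an $\F_p[F/R]$-module of dimension $w$, where $1\leq w<n^{1/3}$. There are positive integers $k=O(\log n)$ and $m=O((\log n)^2)$, and an $F$-module $D$, such that:
\begin{enumerate}
\item[\textup{(i)}] $D\cong(\Z/p^k\Z)^{mw}$ as a group, and $D/pD\cong W^m$ as a module;
\item[\textup{(ii)}] if $R^*=R\cap C_F(D)$ and $U$ is an irreducible $\F_p[F/R^*]$-module, then every extension $D\to E\to U$ of $\Z[F/R^*]$-modules splits as an abelian group.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\ell$ be least such that $2^\ell/(2\ell)>n+2\ell w^2$, so $\ell=O(\log n)$. Put $\Lambda=\Z/p^{2\ell+1}\Z$. Since $F$ is free, its action on $W$ lifts to an action on $\widetilde W=\Lambda^w$. Put $R'=R\cap C_F(\widetilde W)$. Then $\lambda(F/R')\leq n+2\ell w^2<g_\ell$, by~\eqref{witt}.

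Let $\mu$ be the homomorphism from $F$ to the unit group of $\Lambda\langle X_1,\ldots,X_d\rangle$ given by $x_i\mapsto1+p^2X_i$. Its image is a finite $p$-group, consisting of polynomials of degree at most $\ell$. A basic commutator of weight $\ell$ maps to $1+p^{2\ell}b$, where $b$ is the corresponding Lie polynomial, and these Lie polynomials are linearly independent modulo $p$. So the image has order at least $p^{g_\ell}$, and there is some $z\in R'$ with $\mu(z)\neq1$. Write
\[
\mu(z)=1+p^{k-1}f,
\]
where $3\leq k\leq2\ell+1$ and where $f$ is non-zero modulo $p$. Let $a$ be the degree of $f$ modulo $p$, so $1\leq a\leq\ell$.

We next find matrices at which $f$ is invertible. Take commuting indeterminates $\xi_{ij}$ over $\F_p$, and consider the $a\times a$ matrices $B_i=\sum_{j\in\Z/a\Z}\xi_{ij}E_{j,j+1}$, where the $E_{j,j'}$ are matrix units. The monomial $X_{i_1}\cdots X_{i_a}$ evaluates to the diagonal matrix with $j$th entry $\xi_{i_1,j}\xi_{i_2,j+1}\cdots\xi_{i_a,j+a-1}$. So the leading form of $f$ evaluates to a diagonal matrix with non-zero diagonal entries. Hence $\det f(B_1,\ldots,B_d)$ is a non-zero polynomial of degree $a^2$, and it takes a non-zero value over the field of order $p^{2a}>a^2$. Restricting scalars gives matrices over $\F_p$, of size $m=2a^2$, at which $f$ is invertible.

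Lift these to matrices $\widetilde B_i$ over $\Z/p^k\Z$, and let $x_i$ act on $Y=(\Z/p^k\Z)^m$ as $1+p^2\widetilde B_i$. Then $D=\widetilde W\otimes_\Z Y$ satisfies (i). Moreover, $z$ acts on $D$ as $1+p^{k-1}\theta$, where $\theta$ is an additive automorphism of $D$.

To prove (ii), first note that $z^p\in R^*$. Also, $R$ acts trivially on $D/pD$, so $R/R^*$ is a normal $p$-subgroup of $F/R^*$. Hence $z$ acts trivially on $U$. Let $y\in E$, and put $y'=y(z-1)$. Both $y'$ and $py$ lie in $D$, and
\[
py'=(py)(z-1)=p^{k-1}(py)\theta.
\]
So $y'\in p^{k-2}D\leq pD$, and therefore $z$ fixes $y'$. It follows that $y=yz^p=y+py'$, so $p^{k-1}(py)\theta=0$. As $\theta$ is invertible, $py\in pD$. This holds for all $y\in E$, and (ii) follows.
\end{proof}

\begin{Thm}\label{cohomology}
Let $G=F/R$ be finite, and let $W$ be an irreducible $\F_pG$-module of dimension $w$. Put $n=\lambda(G)$. Then
\[
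\dim H^2(G,W)\leq\dim\Hom_F(R,W)\leq\big((d-1)n+O(n^{3/4}+1)\big)w.
\]
\end{Thm}
\begin{proof}
The first inequality follows from~\eqref{five}. For the second, we begin by applying Lemma~\ref{chain} with $D=W$ and $C=C_F(W)$. By~\eqref{euler}, \eqref{five} and (C1), we have $\dim\Hom_F(C,W)=O(w)$. Also $\varepsilon(U_j)=0$ unless $U_j\cong W$. This happens for at most $n/w$ values of $j$, and then $\varepsilon(U_j)\leq w$. So
\begin{equation}\label{first}
\dim\Hom_F(R,W)\leq(d-1)nw+2n+O(w).
\end{equation}
This proves the theorem when $w\geq n^{1/3}$.

Suppose that $w<n^{1/3}$, and take $k$, $m$, $D$ and $R^*$ from Lemma~\ref{lift}. Put $C=C_F(D)$ and $\kappa=k(mw)^2$. Both $\lambda(F/C)$ and $\lambda(R/R^*)$ are at most $\kappa$. The module $D$ has $km$ composition factors, all isomorphic to $W$. So~\eqref{first}, applied to $C$, gives
\[
\lambda(\Hom_F(C,D))\leq km\dim\Hom_F(C,W)=O(kmw\kappa).
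\]
Now $D$ has rank $mw$, and $p^{k-1}D\cong W^m$. We apply Lemma~\ref{chain} to $R^*\leq C$. All the terms $\varepsilon(U_j)$ vanish, and so
\begin{align*}
m\dim\Hom_F(R^*,W)&\leq\lambda(\Hom_F(R^*,D))\\
&\leq(d-1)mw(n+\kappa)+O(kmw\kappa).
\end{align*}
The kernel of restriction from $\Hom_F(R,W)$ to $\Hom_F(R^*,W)$ has dimension at most $w\kappa$. Therefore
\[
\dim\Hom_F(R,W)\leq\big((d-1)n+O(k\kappa)\big)w.
\]
Finally, $k\kappa=O(n^{2/3}(\log n)^6)=O(n^{3/4})$.
\end{proof}

\section{Finite groups in general}
\label{sec:general}

We can now count groups of arbitrary order.

\begin{Thm}\label{general}
Let $N=\prod_pp^{n_p}$ be sufficiently large. Then $\log f_d(N)$ and $\log a_d(N)$ are both equal to
\[
\tfrac{d-1}{2}\sum_pn_p^2\log p+O\Big(\frac{(\log N)^2}{\log\log\log N}\Big).
\]
In the upper bound, the error term may be replaced by $O((\log N)^{7/4})$.
\end{Thm}
\begin{proof}
A direct product of $d$-generator groups of pairwise coprime orders is a $d$-generator group. So $f_d(N)\geq\prod_pf_d(p^{n_p})$. The primes with $n_p<\sqrt{\log N}$ contribute at most $(\log N)^{3/2}$ to $\sum_pn_p^2\log p$. To the other primes we apply Theorem~\ref{p-groups}. Since $\sum_pn_p^2\log p=O((\log N)^2)$, this gives the lower bound.

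By~\eqref{compare}, it remains to give an upper bound for $a_d(N)$. Each normal subgroup of index $N$ is the last term of a chain $F=R_0>R_1>\cdots>R_s$ of normal subgroups whose quotients are chief factors. We count these chains. The orders $N_j=|R_j/R_{j+1}|$ form an ordered factorisation of $N$, and an easy induction shows that there are at most $N^2$ such factorisations. Fix one, and suppose that $R_j$ has been chosen.

Suppose first that $N_j$ is not a prime power. Then $R_j/R_{j+1}\cong T^k$, where $T$ is non-abelian simple and $k\leq\log_2N_j$. By (C2) there are at most $2\log_2N_j$ choices for $T$ and $k$, and $|\Aut(T^k)|\leq N_j^2\,k!$. The subgroup $R_{j+1}$ is the intersection of $R_j$ with the kernel of a homomorphism $F\to\Aut(T^k)$. So the logarithm of the number of choices for $R_{j+1}$ is $O(\log N_j\log\log N)$.

Now suppose that $N_j=p^w$. Then $R_j/R_{j+1}$ is an irreducible $\F_p[F/R_j]$-module $W$ of dimension $w$. There are at most $N$ irreducible modules for $F/R_j$ over $\F_p$, and at most $p^{dw^2}$ modules of dimension $w$ for $F$. Taking the geometric mean of these bounds, the logarithm of the number of choices for $W$ is at most
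\[
\sqrt{dw^2\log p\log N}=O\big(\log N_j\sqrt{\log N}\big).
\]
Once $W$ is chosen, $R_{j+1}$ is the kernel of an element of $\Hom_F(R_j,W)$. Let $p^v$ be the $p$-part of $N_0N_1\cdots N_{j-1}$. By Theorem~\ref{cohomology}, the logarithm of the number of these elements is at most
\[
(d-1)vw\log p+O\big(\log N_j(\log N)^{3/4}\big).
\]

We add these estimates over $j$. Fix $p$, and let $w_1,w_2,\ldots$ be the exponents of $p$ in the successive orders $N_j$. The sum of the products $vw$ for this prime is at most $\sum_{i<i'}w_iw_{i'}\leq\frac12n_p^2$. Since $\sum_j\log N_j=\log N$, we conclude that
\[
\log a_d(N)\leq\tfrac{d-1}{2}\sum_pn_p^2\log p+O\big((\log N)^{7/4}\big).\qedhere
\]
\end{proof}

\begin{Thm}\label{cumulative}
The number of isomorphism classes of $d$-generator groups of order at most $x$, and the number of normal subgroups of index at most $x$ in $F$, both have the form $x^\beta$, where
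\[
\beta=\Big(\frac{d-1}{2}+O\Big(\frac{1}{\log\log\log x}\Big)\Big)\log_2x.
\]
\end{Thm}
\begin{proof}
When $N\leq x$, every exponent $n_p$ is at most $\log_2x$, and so $\sum_pn_p^2\log p\leq\log_2x\log x$. The upper bound follows by summing the estimate of Theorem~\ref{general} over $N\leq x$. For the lower bound, apply Theorem~\ref{p-groups} with $p=2$ and $n=\lfloor\log_2x\rfloor$.
\end{proof}

So the $2$-groups account for the leading term. We do not know whether almost all $d$-generator groups are $2$-groups, but we can show that almost all have a very large Sylow $2$-subgroup.

\begin{Thm}\label{sylow}
There is a constant $\sigma=\sigma(d)$ with the following property. Among the $d$-generator groups of order at most $x$, the proportion whose Sylow $2$-subgroups have order less than $x^{1-\sigma/\log\log\log x}$ tends to $0$ as $x\to\infty$.
\end{Thm}
\begin{proof}
Put $y=\log_2x$. Let $N\leq x$, and write $n_2=(1-\eta)y$, where $0\leq\eta\leq1$. The odd part of $N$ is at most $2^{\eta y}$, so $n_p\leq\frac23\eta y$ for all odd $p$. Hence
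\[
\sum_pn_p^2\log_2p\leq\big((1-\eta)^2+\tfrac23\eta^2\big)y^2\leq(1-\tfrac13\eta)y^2.
\]
Sum the upper bound of Theorem~\ref{general} over those $N$ with $\eta>\sigma/\log\log\log x$. When $\sigma$ is large enough, the total is negligible in comparison with the lower bound of Theorem~\ref{cumulative}.
\end{proof}

We end with two remarks. First, the coefficient $d-1$ in Theorem~\ref{cohomology} cannot be reduced, even for trivial modules over $p$-groups. A smaller coefficient would improve the upper bound in Theorem~\ref{p-groups} and contradict the lower bound. Secondly, we have not determined the true size of the error term in Theorem~\ref{p-groups}. Our error term comes from the restriction on $\ell$ in Lemma~\ref{free section}, and it would be interesting to know whether that restriction can be weakened.

\end{document}
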